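\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:counter}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The Neukirch--Uchida theorem for infinite Galois extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

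\begin{abstract}
Let $L$ be a possibly infinite Galois extension of a number field. Suppose that, for one prime $\ell$, the $\ell$-parts of its local degrees are bounded on a set of primes of positive upper density. We prove that every embedding of the absolute Galois group of $L$ into that of $\bQ$ is a conjugation. Thus $L$ is determined by its absolute Galois group among all algebraic extensions of $\bQ$. Boundedness cannot be replaced by finiteness: we construct two non-isomorphic Galois extensions of $\bQ$, with finite local degree at every prime, whose absolute Galois groups are isomorphic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this article we extend the Neukirch--Uchida theorem to algebraic extensions of $\bQ$ of infinite degree. Our hypothesis involves only local degrees, and only those at a set of primes of arbitrarily small density. We also show that the most obvious local hypothesis, the finiteness of all local degrees, is not sufficient.

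Call a field $F\subseteq\Qbar$ \emph{rigid} if every continuous injective homomorphism $G_F\to G_\bQ$ of absolute Galois groups is conjugation by a unique element of $G_\bQ$. If $F$ is rigid and $F'$ is any algebraic extension of $\bQ$, then every isomorphism $G_F\to G_{F'}$ is induced by a unique automorphism of $\Qbar$ taking $F$ to $F'$. In particular $\Out(G_F)=\Aut(F)$. For two number fields this conclusion is the theorem of Neukirch and Uchida (\cite{Ne}, \cite{Uc}). In infinite degree it can fail badly. For example, by Pop \cite{Po}, the absolute Galois group of the field of totally $p$-adic numbers is a free product of local groups.

Here is our main result.

\begin{thmA}
Let $K$ be a number field, $L/K$ a Galois extension, $\ell$ a rational prime and $k\ge0$. Assume that the primes $\fp$ of $K$ with
\[ \ell^{k+1}\nmid [L_\fp:K_\fp] \]
form a set of positive upper Dirichlet density or, more generally, a substantial set (Definition \ref{def:key}). Then every subfield of a finite extension of $L$ is rigid.
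\end{thmA}

The problem of extending the Neukirch--Uchida theorem to infinite degree was taken up by Ozaki (see the introduction of \cite{MST}). The closest earlier result is that of Minamide, Sawada and Tsujimura (\cite{MST} Theorem D). It concerns pairs of what they call $\ell$-quasi-number fields, examples of which are the subfields of the maximal pro-prime-to-$\ell$ extension of a number field. These examples form the case of Theorem \ref{thm:main} in which $k=0$ and the condition holds at every prime. (We make no claim about other $\ell$-quasi-number fields.) In Theorem \ref{thm:main} nothing is assumed about the second field, about the global degree, or about the primes outside the given set. The theorem applies, for instance, to
\begin{itemize}
\item[-] the compositum of all cyclic extensions of prime degree of a number field;
\item[-] the field generated by the $p$-power torsion of an abelian variety, for all $p\equiv 3 \bmod 8$ together;
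\item[-] the union of all ring class fields of an imaginary quadratic field.
\end{itemize}
Each of these has degree divisible by every integer. In the last one, even the local degree is divisible by every integer at half of the primes. For number fields, density hypotheses occur in a different role in the theory with restricted ramification, cf.\ \cite{Sh}.

If all local degrees are finite, then Neukirch's method recovers all non-archimedean decomposition groups, and one might expect the field to be determined. This is false, even if infinitely many primes split completely.

\begin{thmB}
There are non-isomorphic Galois extensions $L_1,L_2$ of $\bQ$ with $G_{L_1}\cong G_{L_2}$, such that
\begin{itemize}
\item[(i)] for every prime $p$, the completions of $L_1$ and $L_2$ at $p$ are the same finite extension of $\bQ_p$;
\item[(ii)] infinitely many primes split completely in $L_1L_2$.
\end{itemize}
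\end{thmB}

So neither the uniform bound nor the size condition can be dropped from Theorem \ref{thm:main}. We do not obtain a condition which is both necessary and sufficient.

The proof of Theorem \ref{thm:main} begins with Neukirch's local argument. A passage to the limit then shows that an embedding $\sigma\colon G_L\to G_\bQ$ preserves the conjugacy classes of certain pro-$\ell$ elements. Conjugacy classes of procyclic subgroups are also the intermediate step in \cite{MST}. Our difficulty is that the elements under control are fixed powers of the members of an arbitrary set of positive measure, and we know nothing about their products. The new step is to deduce that, after a conjugation, $\sigma$ preserves all double cosets of a single procyclic group. A variant of Uchida's argument with many copies of the regular representation then finishes the proof.

\subsection*{Outline of the article}
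Section \ref{sec:def} contains the definitions and Section \ref{sec:ex} the examples. The local theory is in Section \ref{sec:local} and the global argument in Section \ref{sec:key}. We combine them in Section \ref{sec:appl}, which also gives an application to hyperbolic curves. The counterexample occupies Section \ref{sec:counter} and is independent of the rest.

\subsection*{Notation}
All algebraic extensions of $\bQ$ lie in a fixed $\Qbar$, and $K$ is always a number field. We put $G=G_\bQ$. Homomorphisms are continuous, subgroups are closed, and degrees and indices are supernatural numbers. We write $\mu_V$ for the Haar probability measure of a profinite group $V$.

For a finite place $w$ of $\Qbar$, the decomposition, inertia and wild inertia groups are $D_w\supseteq I_w\supseteq P_w$. The map $\deg\colon D_w\to D_w/I_w=\hat\bZ$ sends Frobenius to $1$. For a place $u$ of an algebraic extension $E/\bQ$, the field $E_u$ is the union of the completions of the finite subextensions. A prime $\fp\mid p$ of $K$ has \emph{degree one} if $K_\fp=\bQ_p$. Its \emph{Frobenius elements} are then the elements of degree $1$ in the groups $D_w\subseteq G_K$ with $w\mid\fp$.

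We write $\epsilon_\ell\in\hat\bZ$ for the idempotent of the factor $\bZ_\ell$. An \emph{$\ell$-element} of a profinite group is an element $g$ with $g^{\epsilon_\ell}=g$.

\section{Substantial sets and bounded extensions}\label{sec:def}

\subsection{Warm-up: limits of Frobenius elements}
Let $S$ be a set of primes of $K$. For an open normal subgroup $U$ of $G$ contained in $G_K$, let $Z_U(S)$ be the union of those cosets of $U$ in $G_K$ which contain Frobenius elements of infinitely many degree one primes in $S$. These sets shrink with $U$, and we put
\[ Z(S)=\bigcap_U Z_U(S). \]
This is a closed subset of $G_K$. Each of its elements is the limit of a sequence of Frobenius elements of pairwise distinct degree one primes in $S$.

\begin{lm}\label{lm:density}
The measure $\mu_{G_K}(Z(S))$ is at least the upper Dirichlet density of $S$.
\end{lm}

\begin{proof}
The set $Z_U(S)$ is stable under conjugation by $G_K$, and it contains the Frobenius elements of all but finitely many degree one primes in $S$. The primes of degree one have density $1$. By Chebotarev's theorem, the measure of $Z_U(S)$ is therefore at least the upper density of $S$. Now let $U$ shrink.
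\end{proof}

\begin{lm}\label{lm:fubini}
Let $Z\subseteq G_K$ be a closed set of positive measure and let $\mathcal V$ be a countable family of subgroups of $G_K$. There is an $x\in Z$ such that $\mu_V\{v\in V: vx\in Z\}>0$ for all $V\in\mathcal V$.
\end{lm}

\begin{proof}
Fix $V$. The elements $x\in Z$ for which the inequality fails form a measurable set, which meets every coset $Vg$ in a null subset of that coset. By Fubini's theorem it is a null set of $G_K$. Countably many such sets cannot cover $Z$.
\end{proof}

\subsection{Key definitions}

\begin{Def}\label{def:key}
\mbox{}
\begin{itemize}
\item[(i)] A set $S$ of primes of $K$ is \textbf{substantial} if $Z(S)$ has positive measure.
\item[(ii)] A Galois extension $L/K$ is \textbf{$\ell$-bounded} if there are $k\geq0$ and a substantial set $S$ such that $\ell^{k+1}\nmid[L_\fp:K_\fp]$ for all $\fp\in S$.
\end{itemize}
\end{Def}

By Lemma \ref{lm:density}, sets of positive upper density are substantial. There are also arbitrarily sparse substantial sets: choosing one new degree one prime for each coset of each $U$ gives $Z(S)=G_K$. If $L/K$ is $\ell$-bounded and $M/K$ is finite Galois, then $LM/K$ is $\ell$-bounded, with the same $S$ and a larger $k$.

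\section{Examples}\label{sec:ex}

\subsection{Sylow subgroups of finite exponent}

\begin{prop}
If an $\ell$-Sylow subgroup of $\Gal(L/K)$ has finite exponent, then $L/K$ is $\ell$-bounded.
\end{prop}

\begin{proof}
Let $\ell^a$ be the exponent. At a prime not above $\ell$, an $\ell$-Sylow subgroup of the decomposition group is metacyclic, so its order divides $\ell^{2a}$.
\end{proof}

\begin{ex}
The proposition applies to pro-prime-to-$\ell$ extensions, and to $p$-adic Lie extensions with $p\ne\ell$. With $\ell=2$ it also applies to the compositum of all cyclic extensions of $K$ of prime degree, and to
\[ \bQ(\mu_{p^\infty}: p\equiv3 \bmod 4)\qquad\text{and}\qquad K(A[p^\infty]:p\equiv 3\bmod 8), \]
where $A\neq0$ is an abelian variety over $K$. For the last field, note that the $2$-part of the order of $\GL_{2\dim A}(\bZ_p)$ is the same for all $p\equiv3\bmod 8$. By Dirichlet's theorem and the Weil pairing, these three fields have degree divisible by every integer.
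\end{ex}

\subsection{Ring class fields}

\begin{ex}
Let $E$ be an imaginary quadratic field and $L$ the union of its ring class fields. Then $L/\bQ$ is Galois, and $\Gal(L/E)=\hat E^\times/E^\times\hat\bQ^\times$, where the hat denotes finite ad\`eles.

If $p$ is inert in $E$, the decomposition group in $L/E$ is a quotient of $E_p^\times/\bQ_p^\times$. Hence $[L_p:\bQ_p]$ divides $2(p+1)p^\infty$. For an odd prime $\ell$ unramified in $E$, the inert primes $p\equiv1\bmod\ell$ have positive density. So $L/\bQ$ is $\ell$-bounded.

If $p=\fp\bar\fp$ splits, a generator of a nontrivial power of $\fp$ has infinite order in $(\mathcal O_E\otimes\bZ_r)^\times/\bZ_r^\times$ for every prime $r\ne p$. Moreover, $p^\infty$ divides the ramification index. Thus every integer divides the local degree at $p$.
\end{ex}

\section{Decomposition groups}\label{sec:local}

\subsection{The local correspondence}
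The first step of the next proof is Neukirch's argument (\cite{Ne}; cf.\ \cite{NSW} 12.1.9).

\begin{prop}\label{prop:local}
Let $w$ be a place of $\Qbar$ above a prime $p\neq\ell$. Let $H$ be a normal subgroup of $D_w$ with $\ell^\infty\nmid[D_w:H]$, and let $\sigma\colon H\to G$ be an injective homomorphism. Then there is a place $w'$ above $p$ such that $\sigma(H)\subseteq D_{w'}$, and $\deg\sigma(g)=\deg g$ for every $\ell$-element $g\in H$.
\end{prop}

\begin{proof}
\emph{Step 1: the place $w'$.} Let $E$ be an algebraic extension of $\bQ(\mu_{2\ell})$. Call a finite place $u$ of $E$ \emph{active} if its local degree over $\bQ$ is not divisible by $\ell^\infty$. The group $\Br(E_u)[\ell]$ has order $\ell$ if $u$ is active, and it vanishes at all other places. The map
\[ \Br(E)[\ell]\longrightarrow\prod_u\Br(E_u)[\ell] \]
is injective, and it surjects onto every finite partial product. Both facts follow from the description of the Brauer group of a number field (\cite{NSW} 8.1.17) by passing to the limit. For injectivity, one uses that the places of $E$ above a finite set of primes form a compact space. For surjectivity, one separates the given places in a finite subextension and corrects the sum of the invariants at one more place. Consequently, if $H^2(G_E,\bF_\ell)$ has order $\ell$, then $E$ has exactly one active place.

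Let $H_0$ be the open normal subgroup of $H$ consisting of those $h$ for which both $h$ and $\sigma(h)$ fix $\mu_{2\ell}$. Let $E$ be the fixed field of $\sigma(H_0)$. For every open subgroup $H_1\subseteq H_0$ the group $H^2(H_1,\bF_\ell)$ has order $\ell$. So every finite extension of $E$ has exactly one active place. In a finite extension, all places above an active place are active. Hence the active place of $E$ has a unique extension $w'$ to $\Qbar$. The group $\sigma(H)$ acts on $E$ and must fix its active place, so it fixes $w'$.

\emph{Step 2: the residue characteristic.} We claim that $H\cap P_w\neq1$. Otherwise the normal subgroups $H$ and $P_w$ commute. Since $H$ contains an open subgroup of an $\ell$-Sylow subgroup of $I_w$, it contains a nontrivial $\ell$-element $\tau\in I_w$ fixing $\mu_p$. For some $j\ge1$ there is a root $\varpi$ of $X^{\ell^j}-p$ with $\tau\varpi=\zeta\varpi$ and $\zeta\neq1$.

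Let $\kappa$ be the maximal tame extension of $\bQ_p$, with valuation $v(p)=1$. Then $\tau$ acts trivially on $\kappa^\times/\kappa^{\times p}=\Hom(P_w,\mu_p)$. Therefore
\[ \frac{1+\zeta\varpi}{1+\varpi}=(1+y)^p \]
for some $y\in\kappa$, and necessarily $v(y)>0$. Subtracting $1$ and comparing valuations gives $p\,v(y)=\ell^{-j}$. This is impossible, as the value group of $\kappa$ is $\bZ_{(p)}$. The claim follows.

The group $P_w$ is a free pro-$p$ group of infinite rank (\cite{NSW} 7.5.1), so its nontrivial normal subgroup $H\cap P_w$ is free and non-abelian. If $w'$ did not lie above $p$, all pro-$p$ subgroups of $D_{w'}$ would be metacyclic. Hence $w'\mid p$.

\emph{Step 3: degrees.} Let $\chi\colon G\to\bZ_\ell^\times$ be the cyclotomic character. On $D_w$ and on $D_{w'}$ it equals $p^{\deg}$. The map $a\mapsto p^a$ is injective on $\bZ_\ell\subseteq\hat\bZ$, so it suffices to show $\chi(\sigma g)=\chi(g)$.

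Let $Q$ be an $\ell$-Sylow subgroup of $H$ containing $g$. It is open in an $\ell$-Sylow subgroup $\bZ_\ell\rtimes\bZ_\ell$ of $D_w$, in which the action is faithful. So $Q$ contains a commutator $\tau\neq1$. We have $\tau\in I_w$ and $\sigma(\tau)\in I_{w'}$. The groups $Q$ and $\sigma(Q)$ inject into the tame quotients, and thus
\[ g\tau g^{-1}=\tau^{\chi(g)},\qquad \sigma(g)\sigma(\tau)\sigma(g)^{-1}=\sigma(\tau)^{\chi(\sigma g)}. \]
As $\sigma(\tau)$ generates a copy of $\bZ_\ell$, the two exponents agree.
\end{proof}

\subsection{Passing to the limit}

\begin{cor}\label{cor:limit}
Let $L/K$ be Galois and let $S$ be a set of primes with $\ell^{k+1}\nmid[L_\fp:K_\fp]$ for all $\fp\in S$. Put $e=\ell^k\epsilon_\ell$. Let $\sigma\colon G_L\to G$ be an injective homomorphism. Then for every $z\in Z(S)$ we have $z^e\in G_L$, and $\sigma(z^e)$ is conjugate to $z^e$ in $G$.
\end{cor}

\begin{proof}
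Write $z=\lim\phi_i$, where the $\phi_i\in D_{w_i}$ are Frobenius elements of distinct degree one primes in $S$, none of them above $\ell$. The group $H_i=G_L\cap D_{w_i}$ is normal in $D_{w_i}$, and the $\ell$-part of its index divides $\ell^k$. Hence $\phi_i^e$ is an $\ell$-element of $H_i$. By Proposition \ref{prop:local}, and since $G$ is transitive on the places above a rational prime, there are $c_i\in G$ with
\[ c_i^{-1}\sigma(\phi_i^e)c_i\in\phi_i^eI_{w_i}. \]
Each open normal subgroup of $G$ contains $I_{w_i}$ for almost all $i$. Passing to a subsequence along which $c_i$ converges, we obtain both assertions.
\end{proof}

\section{Homomorphisms preserving many conjugacy classes}\label{sec:key}

\subsection{Key result}

\begin{thm}\label{thm:key}
Let $N\neq1$ be a normal subgroup of $G_K$, let $\sigma\colon N\to G$ be a homomorphism, and let $e=\ell^k\epsilon_\ell$. Assume that there is a closed set $Z\subseteq G_K$ of positive measure such that, for all $z\in Z$, the element $z^e$ lies in $N$ and is conjugate in $G$ to $\sigma(z^e)$. Then $\sigma$ is conjugation by a unique element of $G$.
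\end{thm}

For the rest of this section we fix a normal subgroup $N\ne1$ of $G_K$.

\subsection{Test homomorphisms}
By a \emph{level} we mean a surjection $\rho\colon G\to\Gamma$ onto a finite group, together with an open normal subgroup $U$ of $G$ contained in $G_K\cap\ker\rho$. We then write $N_1=N\cap U$. This is a normal subgroup of $G_K$. The level is \emph{adapted} to a homomorphism $\sigma\colon N\to G$ if $\rho\sigma(N_1)=1$. For given $\rho$ and $\sigma$ this holds once $U$ is small enough.

\begin{lm}\label{lm:ikeda}
For every level $(\rho,U)$ and every finite $\Gamma$-module $A$, there is a homomorphism $\pi\colon G\to A\rtimes\Gamma$ which lifts $\rho$ and satisfies $\pi(U)=A$.
\end{lm}

\begin{proof}
By Ikeda's theorem (\cite{FJ} Proposition 16.4.5), every finite split embedding problem with abelian kernel over a number field has a surjective solution. Apply this to $A\rtimes G/U\to G/U$ and project to $A\rtimes\Gamma$.
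\end{proof}

We call such a $\pi$ a \emph{test homomorphism} and write $A$ additively. If the level is adapted to $\sigma$, both $\pi$ and $\pi\sigma$ map $N_1$ to $A$. For $\gamma\in\Gamma$ we can then form the homomorphism
\[ \delta_\gamma=\pi\sigma-\gamma\pi\colon N_1\longrightarrow A. \]
For $h\in N$ and $b\in N_1$ it satisfies
\begin{equation}\label{eq:delta}
\delta_\gamma(hbh^{-1})-\rho\sigma(h)\,\delta_\gamma(b)=\bigl(\rho\sigma(h)\gamma-\gamma\rho(h)\bigr)\pi(b).
\end{equation}

\begin{lm}\label{lm:size}
\mbox{}
\begin{itemize}
\item[(i)] Let $\rho(N)\neq1$ and let $\pi$ be a test homomorphism with $A=\bF_3[\Gamma]^n$. If $\gamma\neq\gamma'$ are elements of $\Gamma$, then $(\gamma-\gamma')\pi(N_1)$ has at least $3^n$ elements.
\item[(ii)] The centralizer of $N$ in $G$ is trivial.
\item[(iii)] Every topologically finitely generated normal subgroup of $N$ is trivial.
\end{itemize}
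\end{lm}

\begin{proof}
(i): Choose $h\in N$ with $\eta=\rho(h)\neq1$. The commutators of $h$ with elements of $U$ lie in $N_1$, so $\pi(N_1)\supseteq(\eta-1)A$. The coefficient of $\gamma$ in $(\gamma-\gamma')(\eta-1)$ is $-1$ or $-2$. So this element of $\bF_3[\Gamma]$ is non-zero, which gives (i).

(ii): If $g$ centralizes $N$, then $(\rho(g)-1)\pi(N_1)=0$. By (i), $\rho(g)=1$ whenever $\rho(N)\neq1$. Hence $g=1$.

(iii): Let $R\neq1$ be normal in $N$ and generated by $r$ elements. Choose $h\in R$ and $\rho$ with $\rho(h)\ne1$. The group $\pi(R)\cap A$ has index at most $|\Gamma|$ in $\pi(R)$, so it is generated by $r|\Gamma|$ elements. It contains $(\rho(h)-1)\pi(N_1)$. For $n>r|\Gamma|$ this contradicts (i).
\end{proof}

\subsection{Double cosets}
The next lemma is the main step. A lower bound for a density gives an upper bound, independent of the coefficients, for the failure of a local-global principle; this technique is used for Shafarevich--Tate groups in \cite{Iv} Section 4. We apply it twice, and then enlarge the coefficients until the bounded error can be cancelled.

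\begin{lm}\label{lm:double}
Under the assumptions of Theorem \ref{thm:key}, there are a procyclic subgroup $C\subseteq G$ and an element $c\in G$ such that $c^{-1}\sigma(h)c\in ChC$ for all $h\in N$.
\end{lm}

\begin{proof}
Apply Lemma \ref{lm:fubini} to the groups $U$ and $N\cap U$, where $U$ runs through the open normal subgroups of $G$ contained in $G_K$. Let $x\in Z$ be the resulting element and $C$ the subgroup it generates. By compactness, it suffices to find for every finite quotient $\rho\colon G\to\Gamma$ an element $\gamma\in\Gamma$ with
\begin{equation}\label{eq:goal}
\gamma^{-1}\rho\sigma(h)\gamma\in\rho(ChC)\qquad\text{for all }h\in N.
\end{equation}

Choose $U$ so that $(\rho,U)$ is adapted to $\sigma$. Choose $\eta>0$ such that $\mu_V\{v\in V:vx\in Z\}\geq\eta$ for both $V=U$ and $V=N_1$. Put
\[ d=[G:U],\qquad t=d\ell^k,\qquad f=de=t\epsilon_\ell,\qquad s=\lfloor|\Gamma|/\eta\rfloor!\,. \]
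For every $z\in Z$, the element $z^f$ lies in $N_1$ and is conjugate to $\sigma(z^f)$. Now choose $m$ with $\ell^m>s^2t^3d$, and a test homomorphism $\pi$ with $A=(\bZ/\ell^m\bZ)[\Gamma]$.

Let $B$ be the maximal abelian pro-$\ell$ quotient of $N_1$, written additively. It is a $G_K$-module on which $N_1$ acts trivially. The maps $\pi$ and $\delta_\gamma$ on $N_1$ factor through $B$, and $\pi\colon B\to A$ is $G_K$-equivariant. On $A$ and on $B$ define the operator
\[ \Theta=\lim_{j\to f}\,(1+x+\dots+x^{j-1}), \]
where $j$ runs through positive integers tending to $f$ in $\hat\bZ$. The limit exists because the sum is periodic in $j$ on every finite module. On $x$-invariant elements, $\Theta$ is multiplication by $t$. On $B$ we have $(x-1)\Theta=x^f-1=0$, since $x^f\in N_1$. So, writing $B^x$ for the invariants,
\begin{equation}\label{eq:theta}
tB^x\subseteq\Theta B\subseteq B^x.
\end{equation}
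Expanding $(vx)^j=v\cdot xvx^{-1}\cdots x^{j-1}vx^{1-j}\cdot x^j$ and passing to the limit, we get
\begin{align}
(bx)^f&=\Theta b+x^f\quad\text{in }B, &&\text{for }b\in N_1,\label{eq:powB}\\
\pi\bigl((ux)^f\bigr)&=\Theta\pi(u)+\pi(x^f)\quad\text{in }A, &&\text{for }u\in U.\label{eq:powA}
\end{align}

\emph{Step 1: there is a $\gamma\in\Gamma$ with $st\,\delta_\gamma(B^x)=0$.} If $b\in N_1$ and $bx\in Z$, then $\delta_\gamma((bx)^f)=0$ for some $\gamma$ depending on $b$. One value of $\gamma$ works for a set of $b$ of measure at least $\eta/|\Gamma|$. By \eqref{eq:powB}, this set lies in a single fibre of the homomorphism $\delta_\gamma\circ\Theta\colon N_1\to A$. The image of this homomorphism therefore has at most $|\Gamma|/\eta$ elements, so it is killed by $s$. Now use \eqref{eq:theta}.

\emph{Step 2: there is a $b_0\in B^x$ with $\pi(b_0)=st^2\nu$, where $\nu=\sum_{g\in\rho(C)}g$.} Let $A'=\{a\in A:\Theta a\in\pi(B)\}$. If $u\in U$ and $ux\in Z$, then $(ux)^f$ and $x^f$ lie in $N_1$, and \eqref{eq:powA} shows $\pi(u)\in A'$. Since $\pi(U)=A$, the index of $A'$ is at most $1/\eta$. Hence $s\nu\in A'$. As $\nu$ is $x$-invariant, this means $st\nu=\pi(b)$ for some $b\in B$. Take $b_0=\Theta b$.

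\emph{Step 3: proof of \eqref{eq:goal}.} Let $h\in N$ and $h_i=x^ihx^{-i}\in N$. Since $x^d\in U$, we have $h_dh_0^{-1}\in N_1$. Therefore the element $b_1=\sum_{i=0}^{d-1}h_ib_0$ lies in $B^x$. Apply \eqref{eq:delta} to the pairs $(h_i,b_0)$, sum over $i$ and multiply by $st$. By Step 1, applied to $b_0$ and $b_1$, the left side vanishes. We obtain
\[ s^2t^3\Bigl(\sum_{i=0}^{d-1}\rho\sigma(h_i)\gamma\nu-\sum_{i=0}^{d-1}\gamma\rho(h_i)\nu\Bigr)=0\qquad\text{in }(\bZ/\ell^m\bZ)[\Gamma]. \]
Regarded in $\bZ[\Gamma]$, each of the two sums has coefficients between $0$ and $d$. By the choice of $m$ they are equal in $\bZ[\Gamma]$. The group element $\rho\sigma(h)\gamma$ has a positive coefficient in the first sum, hence also in the second. So it lies in $\gamma\rho(h_i)\rho(C)$ for some $i$, which gives \eqref{eq:goal}.
\end{proof}

The counting argument in the following proof is modelled on \cite{Uc}.

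\begin{lm}\label{lm:inner}
Let $C\subseteq G$ be procyclic and let $\sigma\colon N\to G$ be a homomorphism with $\sigma(h)\in ChC$ for all $h\in N$. Then $\sigma$ is conjugation by an element of $C$.
\end{lm}

\begin{proof}
Let $(\rho,U)$ be a level adapted to $\sigma$ with $\rho(N)\neq1$. Choose $n$ with $3^n>9|\Gamma|^2$, and a test homomorphism $\pi$ with $A=\bF_3[\Gamma]^n$. The group $A_0=A\cap\pi(C)$ is cyclic, so it has at most $3$ elements.

For $b\in N_1$ write $\sigma(b)=c_1bc_2=(c_1bc_1^{-1})(c_1c_2)$ with $c_1,c_2\in C$. Then $\delta_{\rho(c_1)}(b)=\pi(c_1c_2)\in A_0$. Thus $N_1$ is the union of the subgroups $\delta_\gamma^{-1}(A_0)$ with $\gamma\in\rho(C)$. One of them has index at most $|\Gamma|$, and for this $\gamma$ we have $|\delta_\gamma(N_1)|\le3|\Gamma|$.

By \eqref{eq:delta}, for every $h\in N$ the group $(\rho\sigma(h)\gamma-\gamma\rho(h))\pi(N_1)$ has at most $9|\Gamma|^2$ elements. Lemma \ref{lm:size}(i) forces $\rho\sigma(h)=\gamma\rho(h)\gamma^{-1}$. We conclude by compactness of $C$.
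\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Take $c$ and $C$ from Lemma \ref{lm:double} and apply Lemma \ref{lm:inner} to $h\mapsto c^{-1}\sigma(h)c$. Uniqueness follows from Lemma \ref{lm:size}(ii).
\end{proof}

\section{Anabelian applications}\label{sec:appl}

\subsection{Rigidity}

\begin{thm}\label{thm:main}
If $L/K$ is an $\ell$-bounded Galois extension, then every subfield $F$ of a finite extension of $L$ is rigid.
\end{thm}

\begin{proof}
Replacing $L$ by its compositum with a finite Galois extension of $K$, we may assume that $L$ contains $F$ and the Galois closure $K'$ of $K/\bQ$. The group $N=G_L$ is nontrivial, because some local degree of $L$ is not divisible by $\ell^\infty$.

Let $\sigma\colon G_F\to G$ be injective. By Corollary \ref{cor:limit} and Theorem \ref{thm:key}, its restriction to $N$ is conjugation by a unique element of $G$. So we may assume that $\sigma$ is the identity on $N$, and it remains to show that it is the identity on $G_F$.

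If $g\in G_F$ normalizes a subgroup $N'\supseteq N$ on which $\sigma$ is the identity, then $g^{-1}\sigma(g)$ centralizes $N'$. Hence $\sigma(g)=g$ by Lemma \ref{lm:size}(ii). Taking $N'=N$, we see that $\sigma$ is the identity on $G_{FK'}$. This group is normal in $G_F$ and contains $N$, so taking $N'=G_{FK'}$ finishes the proof.
\end{proof}

\subsection{Hyperbolic curves}

\begin{cor}
Let $L/K$ be an $\ell$-bounded Galois extension which has finite local degree at some finite prime. Let $L'$ be any Galois extension of a number field. Let $X/L$ and $X'/L'$ be hyperbolic curves. Then every isomorphism $\pi_1(X)\to\pi_1(X')$ is, up to an inner automorphism, induced by an isomorphism of schemes $X\to X'$.
\end{cor}

\begin{proof}
The geometric fundamental groups are finitely generated and normal. By Lemma \ref{lm:size}(iii) they correspond to each other. By Theorem \ref{thm:main}, the induced isomorphism $G_L\to G_{L'}$ comes from an automorphism of $\Qbar$. We may thus assume that $L=L'$ and that the given isomorphism lies over $G_L$. The field $L$ embeds into a finite extension of some $\bQ_p$. Over such a field, every isomorphism over $G_L$ between fundamental groups of hyperbolic curves is geometric, by Mochizuki's theorem (\cite{Mo} Theorem A).
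\end{proof}

\section{Finite local degrees are not sufficient}\label{sec:counter}

\begin{thm}\label{thm:counter}
There are non-isomorphic Galois extensions $L_1,L_2$ of $\bQ$ with $G_{L_1}\cong G_{L_2}$, such that
\begin{itemize}
\item[(i)] for every prime $p$, the completions of $L_1$ and $L_2$ at $p$ are the same finite extension of $\bQ_p$;
\item[(ii)] infinitely many primes split completely in $L_1L_2$.
\end{itemize}
\end{thm}

We build the isomorphism by a back-and-forth argument, imposing conditions at finitely many primes at a time. The lifting property needed at each stage is a finite-level form of the free product theorem in \cite{Po}. For local-global principles with respect to infinitely many places, see also \cite{Er}.

\subsection{A lifting lemma}
We use the following theorem of Moret-Bailly (\cite{MB} Th\'eor\`eme 1.3). Let $X$ be a smooth geometrically connected variety over a number field $E$, let $T$ be a finite set of places, and let $\Omega_v\subseteq X(E_v)$ be non-empty and open for $v\in T$. Then there are a finite extension $E'/E$ in which $T$ splits completely and a point of $X(E')$ which is mapped into $\Omega_v$ by every $E$-embedding $E'\to E_v$, for all $v\in T$. The next lemma is a standard consequence.

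\begin{lm}\label{lm:MB}
Let $r\colon B\to A$ be a surjection of finite groups and $\phi\colon G_E\to A$ a homomorphism. For $v\in T$ fix a decomposition group $G_{E_v}\subseteq G_E$ and a lift $\phi_v\colon G_{E_v}\to B$ of the restriction of $\phi$. Then there are a finite extension $E'/E$ in which $T$ splits completely and a lift $\tilde\phi\colon G_{E'}\to B$ of the restriction of $\phi$ with the following property. For all $v\in T$ and $\tau\in G_E$, the homomorphism $g\mapsto\tilde\phi(\tau g\tau^{-1})$ on $G_{E_v}$ is $B$-conjugate to $\phi_v$.
\end{lm}

\begin{proof}
Embed $B$ in $\GL_n(\bQ)$. The group $A$ acts on $\GL_n/\ker r$ from the right; let $X$ be the twist of this variety by $\phi$. A point of $X$ over a field $E'\supseteq E$ is represented by a matrix $y\in\GL_n(\overline{E'})$ with $y^{-1}g(y)\in r^{-1}(\phi(g))$ for all $g\in G_{E'}$. The map $g\mapsto y^{-1}g(y)$ is then a homomorphism lifting $\phi$. By Hilbert's Theorem 90, every lift arises in this way.

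The $B$-conjugacy class of this lift is the class of the fibre of the $B$-torsor $\GL_n\to\GL_n/B$ above the image of the point. So it is locally constant on $X(E_v)$. Let $\Omega_v$ be the set on which it equals the class of $\phi_v$, and apply Moret-Bailly's theorem.
\end{proof}

Fix a place $w_p$ of $\Qbar$ above each prime $p$, and put $D_p=D_{w_p}$. Let $\Sigma$ be a finite set of primes, and let $U_p$ be an open normal subgroup of $D_p$ for each $p\in\Sigma$. Let $M$ be the normal subgroup of $G$ generated by the $U_p$. By weak approximation and Krasner's lemma, there is a finite Galois extension of $\bQ$ whose completion at each $p\in\Sigma$ is the fixed field of $U_p$. This extension is fixed by $M$. Hence, for all sufficiently small open normal subgroups $W$ of $G$,
\begin{equation}\label{eq:completion}
MW\cap D_p=U_p\qquad\text{for all }p\in\Sigma.
\end{equation}

For a homomorphism $\phi$ from $M$ to a finite group $A$ and for $g\in G$, write $\phi^g(u)=\phi(gug^{-1})$. The \emph{type} of $\phi$ at $p\in\Sigma$ is the finite set
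\[ T_p(\phi)=\{\phi^g|_{U_p}:g\in G\}\subseteq\Hom(U_p,A). \]
It is stable under conjugation by $D_p$ on the source and by $\phi(M)$ on the target.

\begin{lm}\label{lm:lift}
Let $\phi\colon M\to A$ and $\psi\colon M\to B$ be surjections onto finite groups. Let $r\colon B\to A$ be a surjection with $T_p(r\psi)=T_p(\phi)$ for all $p\in\Sigma$. Then there is a surjection $\tilde\phi\colon M\to B$ with $r\tilde\phi=\phi$ and $T_p(\tilde\phi)=T_p(\psi)$ for all $p\in\Sigma$.
\end{lm}

\begin{proof}
Choose $W$ satisfying \eqref{eq:completion} and $\phi(M\cap W)=1$. Let $E$ be the fixed field of $MW$, and extend $\phi$ to $G_E=MW$ trivially on $W$. The places $v\mid p$ of $E$ correspond to the double cosets $G_EgD_p$, and $gU_pg^{-1}$ is a decomposition group at $v$. As $g$ runs through the double coset, $\phi^g|_{U_p}$ runs through an orbit of $A\times D_p$ in $T_p(\phi)$. Every orbit belongs to at least one place.

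Shrink $W$ so that it fixes a multiquadratic field of large degree in which $\Sigma$ splits completely. This multiplies the number of places belonging to each orbit by a large integer. So we may assume that each orbit belongs to at least $|T_p(\psi)|$ places. For every $v\mid p$ we can then choose $g_v$ in its double coset and $t_v\in T_p(\psi)$ with $rt_v=\phi^{g_v}|_{U_p}$, in such a way that every element of $T_p(\psi)$ is one of the $t_v$. Put
\[ \phi_v(g_vug_v^{-1})=t_v(u)\qquad(u\in U_p). \]
In addition, for each $b\in\ker r$ choose a new finite place $v$ of $E$ with $\phi(G_{E_v})=1$. Let $\phi_v$ be the unramified homomorphism sending Frobenius to $b$.

Let $E'$ and $\tilde\phi$ be given by Lemma \ref{lm:MB}. All places above $\Sigma$ split completely in $E'/E$, so $M\subseteq G_{E'}$. Any $g\in G$ can be written as $\tau g_v\delta$ with $v\mid p$, $\tau\in G_E$ and $\delta\in D_p$. Then $\tilde\phi^g|_{U_p}$ is $B$-conjugate to $u\mapsto t_v(\delta u\delta^{-1})$. It follows that $T_p(\tilde\phi)$ is contained in $T_p(\psi)$ and meets each of its $B$-conjugacy classes. Thus it suffices to prove $\tilde\phi(M)=B$.

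The group $H=\tilde\phi(G_{E'})$ satisfies $B=H\ker r$. By the additional places, it meets every $B$-conjugacy class in $\ker r$. Hence $H\cap\ker r$ meets every conjugacy class of the group $\ker r$. A finite group is not the union of the conjugates of a proper subgroup, so $H=B$. Consequently $\tilde\phi(M)$ is normal in $B$. It therefore contains the images of all elements of all the sets $T_p(\psi)$, and these images generate $\psi(M)=B$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We construct finite sets $\Sigma_0\subseteq\Sigma_1\subseteq\cdots$ of primes, with a subgroup $U_p$ for each of their members. Let $M_n$ be the normal subgroup of $G$ generated by the $U_p$ with $p\in\Sigma_n$. At the same time we construct
\begin{itemize}
\item[-] surjections $\phi_n,\psi_n\colon M_n\to A_n$ onto a finite group, having the same type at each $p\in\Sigma_n$;
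\item[-] open normal subgroups $W_0\supseteq W_1\supseteq\cdots$ of $G$, such that $\phi_n$ and $\psi_n$ are trivial on $M_n\cap W_n$, and \eqref{eq:completion} holds for $\Sigma_n$, $M_n$ and $W_n$.
\end{itemize}
We always extend $\phi_n$ and $\psi_n$ to $M_nW_n$ trivially on $W_n$.

Let $E_1$ and $E_2$ be the splitting fields of $X^3-3$ and $X^3-5$. Take $\Sigma_0=\{2\}$, $U_2=D_2$, $A_0=S_3$ and $W_0=G_{E_1E_2}$. Let $\phi_0$ and $\psi_0$ be the actions on the roots of the two polynomials. Both are unramified at $2$ and send Frobenius to a transposition. So they are surjective on $M_0$ and have the same type. The group $\Gal(E_1E_2/\bQ)=(\bZ/3\bZ)^2\rtimes\{\pm1\}$ is generated by the conjugates of any involution, so $M_0W_0=G$.

Suppose stage $n$ is complete. Let $p$ be the least prime outside $\Sigma_n$. Let $p'\notin\Sigma_n\cup\{p\}$ be a prime with $D_{p'}\subseteq W_n$. Put
\[ \Sigma_{n+1}=\Sigma_n\cup\{p,p'\},\qquad U_p=D_p\cap W_n,\qquad U_{p'}=D_{p'}. \]
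Then $M_{n+1}\subseteq M_nW_n$. The restrictions of $\phi_n$ and $\psi_n$ to $M_{n+1}$ still have equal types, since at the two new primes both types consist of the trivial homomorphism.

Let $\psi'$ be the projection of $M_{n+1}$ onto $B=M_{n+1}/(M_{n+1}\cap W_n)$, and let $r\colon B\to A_n$ be induced by $\psi_n$. Lemma \ref{lm:lift} gives a surjection $\phi'\colon M_{n+1}\to B$ which lifts $\phi_n$ and has the same types as $\psi'$. Next let $\phi_{n+1}$ be the projection onto $A_{n+1}=M_{n+1}/(\ker\phi'\cap W_n)$, and let $r'\colon A_{n+1}\to B$ be induced by $\phi'$. A second application of Lemma \ref{lm:lift} gives a surjection $\psi_{n+1}\colon M_{n+1}\to A_{n+1}$ which lifts $\psi'$ and has the same types as $\phi_{n+1}$.

Finally, choose $W_{n+1}\subseteq W_n$ small enough to satisfy the requirements above and to lie in the $n$-th member of a fixed neighbourhood basis of $1\in G$. With $r_n=rr'$ we then have, on $M_{n+1}W_{n+1}$,
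\begin{equation}\label{eq:compat}
r_n\phi_{n+1}=\phi_n,\qquad r_n\psi_{n+1}=\psi_n,\qquad \ker\phi_{n+1}\subseteq W_n,\qquad\ker\psi_{n+1}\subseteq W_n.
\end{equation}

Let $M$ be the closure of $\bigcup_nM_n$ and let $L$ be its fixed field. We have $M_n\subseteq M\subseteq M_nW_n$ for all $n$. By \eqref{eq:compat} and $\bigcap_nW_n=1$, the $\phi_n$ and the $\psi_n$ define two isomorphisms
\[ \phi,\psi\colon M\longrightarrow\varprojlim A_n. \]
Put $L_1=LE_1$ and $L_2=LE_2$. The automorphism $\psi^{-1}\phi$ of $M$ maps $M\cap\ker\phi_0=G_{L_1}$ onto $M\cap\ker\psi_0=G_{L_2}$.

Since $MW_0=G$, we have $L\cap E_1E_2=\bQ$, and so $L_1\neq L_2$. Both fields are Galois over $\bQ$, hence they are not isomorphic.

By \eqref{eq:completion}, $M\cap D_p=U_p$ for every prime $p$. For $p\neq2$ we have $U_p\subseteq W_0$, so both completions at $p$ are the fixed field of $U_p$. At $2$, both are the unramified quadratic extension of $\bQ_2$. This proves (i). Each of the primes $p'$ satisfies $D_{p'}\subseteq M\cap W_0=G_{L_1L_2}$, which proves (ii).
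\end{proof}

\end{document}
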